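\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cxx}{\mathbf{x}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ev}{ev}

\title{The Dehn function of two-dimensional Higman-Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Brin-Thompson group $2V$ has exponential Dehn function.
The same holds for the two-dimensional analogue of every Higman-Thompson group, and for Stein's groups $F_{p,q}$ and $V_{p,q}$ with $p$ and $q$ coprime.
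A superpolynomial lower bound for $2V$ was previously known under the hypothesis $\mathrm{NP}\neq\mathrm{coNP}$.
The bound given here is unconditional, and is attained by explicit commutators.
The matching upper bound comes from a filling algorithm which works in every dimension.
\end{abstract}

\section{Introduction}

Thompson's groups $F<T<V$ date from 1965, and $T$ and $V$ were the first infinite simple groups known to be finitely presented.
Higman \cite{Hig} placed $V$ in a family $G_{n,r}$, whose elements may be described by repeatedly cutting Cantor sets into $n$ parts and rearranging the parts.
More finitely presented groups appear when several kinds of cut are allowed.
Stein \cite{St} cut an interval into either $p$ or $q$ equal parts, obtaining groups $F_{p,q}<T_{p,q}<V_{p,q}$.
Brin \cite{B04} cut a product of $s$ Cantor sets along any one of its coordinates, obtaining simple groups $sV$.
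Mart\'inez-P\'erez and Nucinkis \cite{MPN} extended Higman's algebraic method to cover both constructions.
We call the number of kinds of cut the \emph{dimension}.

The subject of this paper is the Dehn function of these groups: that is, the number of applications of defining relations needed to reduce a word of length $\ell$, representing the identity, to the empty word.

In dimension one the classical decision problems are well behaved.
Higman's solution of the conjugacy problem in $G_{n,r}$ was completed, and extended to the power conjugacy problem, by Barker, Duncan and Robertson \cite{BDR}.
The Dehn function is quadratic for $F$, by Guba \cite{Gu06}, and for $T$, by Migliorini \cite{Mig}.
For $V$, Guba \cite{Gu00} gave the upper bound $\ell^{11}$, which Lorrain \cite{Lor} has lowered to $\ell^6$.
Weis \cite{Wei} has obtained polynomial bounds for the Higman-Thompson groups in general.

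Much less has been known in dimension two.
Birget \cite{Bir} proved that the word problem of $sV$ is coNP-complete for $s\ge2$, so a polynomial Dehn function would force $\mathrm{NP}=\mathrm{coNP}$.
We know of no earlier unconditional lower bound, for $2V$ or for Stein's groups, beyond the quadratic bound which holds in every non-hyperbolic group.
The first finitely presented simple groups shown to have at least exponential Dehn function were constructed for the purpose by Zaremsky \cite{Z}, among the R\"over-Nekrashevych groups.

Here we determine the Dehn function in dimension two.
The main result, Theorem~\ref{thm:main}, is that \emph{the Dehn function of $2V$ is equivalent to $2^\ell$}.
The same is true with any two alphabets and any number of roots, and for $F_{p,q}$ and $V_{p,q}$ whenever $p$ and $q$ are coprime.
The upper bound holds in all dimensions.
We do not obtain the lower bound in dimension three or more, and for $T_{p,q}$ we prove only the lower bound.

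The lower bound uses no complexity theory.
In $2V$ there is a short word which changes the $m$th digit of the first coordinate, and another which changes the $m$th digit of the second, and these commute.
We show that, for each point of the Cantor square, any diagram for this relation has a vertex which magnifies measure near that point by a factor of order $4^m$.
A single bijection can do this only on a set of measure of order $4^{-m}$, so exponentially many vertices are needed.

The geometry behind this argument is that a horosphere in a product of two trees is not coarsely simply connected.
Obstructions of this kind account for the exponential Dehn functions of Sol \cite{Ep,CT}, of $\mathrm{PSL}_2(\ZZ[1/p])$ \cite{Tab} and of Baumslag's metabelian group \cite{KR}.
Here no single action supplies the obstruction: we use the germs at all points at once, and count them by measure.
Short words which act on remote digits appear already in \cite{Bir}, and in the work on distortion of Burillo and Cleary \cite{BC} and Wladis \cite{Wl}.
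The upper bound is proved in the graph of bases, which goes back to Higman, Brown \cite{Br} and Stein.

The paper is arranged as follows.
Section~\ref{sec:bases} introduces bases and defines the groups.
Section~\ref{sec:lower} contains the lower bound, and Section~\ref{sec:upper} the filling algorithm.
These two sections are independent of one another, and are combined in Section~\ref{sec:main}.
The principal steps are:
\begin{itemize}
\item Lemma~\ref{lem:criterion}, which turns a winding number into a lower bound on area;
\item Propositions~\ref{prop:brin} and~\ref{prop:stein}, which give words of non-zero winding number;
\item Lemma~\ref{lem:park}, which removes one term from a path of forests; and
\item Algorithm~\ref{alg:fill}, which fills a closed path of bases.
\end{itemize}

\section{Bases and groups}\label{sec:bases}

\subsection{Expansions and contractions}

Fix integers $r,s\ge1$ and $n_1,\dots,n_s\ge2$, and let $N=\max_i n_i$.
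The indices $i=1,\dots,s$ are called \emph{colours}.
We consider a probability space $Y$, with maps $\alpha_{i,k}\colon Y\to Y$ for $0\le k<n_i$, of one of two types.
\begin{description}
\item[Type (B).] $Y=\prod_{i=1}^s\{0,\dots,n_i-1\}^{\NN}$, with the uniform product measure, and $\alpha_{i,k}$ puts the digit $k$ in front of the $i$th coordinate.
\item[Type (S).] The $n_i$ are pairwise coprime, $Y=[0,1)$ with Lebesgue measure, and $\alpha_{i,k}(y)=(y+k)/n_i$.
\end{description}
In both cases the following hold.
\begin{enumerate}[(C1)]
\item For each $i$, the maps $\alpha_{i,k}$ are injective and their images partition $Y$.
\item For $i\ne j$, the set of composites $\alpha_{i,k}\alpha_{j,l}$ equals the set of composites $\alpha_{j,l}\alpha_{i,k}$.
\item A composite $w$ of these maps determines the number $\deg_i w$ of its factors of colour $i$.
\end{enumerate}

Let $X$ be the disjoint union of $r$ copies of $Y$, with the normalised measure $\mu$.
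In type (S) we identify $X$ with $[0,r)$.
Let $\cxx$ be the set of the $r$ inclusions $Y\to X$.
For an injection $b\colon Y\to X$ write $b\alpha_{i,k}=b\circ\alpha_{i,k}$.

\begin{definition}
Let $B$ be a set of injections $Y\to X$ whose images partition $X$.
A \emph{simple expansion} of $B$, of colour $i$, replaces some $b\in B$ by $b\alpha_{i,0},\dots,b\alpha_{i,n_i-1}$.
The reverse operation is a \emph{simple contraction}.
An \emph{expansion} of $B$ is the result of a finite sequence of simple expansions.
A \emph{basis} is a set obtained from $\cxx$ by finitely many simple expansions and contractions.
The \emph{graph of bases} has an edge joining each basis to each of its simple expansions.
\end{definition}

By (C1), any $n_i$ distinct elements of a basis, taken in any order, have a unique contraction of colour $i$.
For $s=1$ this is Higman's calculus of bases, as set out in \cite[Section~3]{BDR}.

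Expansions are recorded by trees.
A \emph{tree on $b$} is either the single vertex $b$, or a root $b$, marked with a colour $i$, to which are attached trees on $b\alpha_{i,0},\dots,b\alpha_{i,n_i-1}$.
Every leaf has the form $bw$, and we call $\deg_i w$ its \emph{$i$-degree}.
This is the number of vertices of colour $i$ above the leaf.
By (C3) it depends only on $b$ and the leaf, and not on the tree.

Suppose that a vertex has colour $i$ and all its children have colour $j\ne i$.
By (C2) we may reverse the order of these two colours, keeping the same $n_in_j$ grandchildren and the trees on them.
We call this an \emph{interchange}.

\begin{lemma}\label{lem:inter}
Let $\mathcal T$ be a tree on $b$ with $M$ leaves.
\begin{enumerate}
\item If every leaf has positive $i$-degree, then at most $M-1$ interchanges convert $\mathcal T$ to a tree whose root has colour $i$.
\item If $\mathcal T'$ is a tree on $b$ with the same leaves, then at most $M^2$ interchanges convert $\mathcal T$ to $\mathcal T'$.
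\end{enumerate}
\end{lemma}
\begin{proof}
Both statements are proved by induction on $M$.

For the first, suppose that the root has colour $j\neq i$.
The trees on its children satisfy the same hypothesis, so all the children may be given colour $i$.
One more interchange gives the root colour $i$.
If these trees have $M_0,M_1,\dots$ leaves then the total is at most $\sum(M_k-1)+1\le M-1$.

For the second we may assume that $M>1$.
If the root of $\mathcal T'$ has colour $i$ then every leaf has positive $i$-degree, so we may give the root of $\mathcal T$ colour $i$.
The two trees on $b\alpha_{i,k}$ now have the same leaves, namely those whose images lie in the image of $b\alpha_{i,k}$.
If there are $M_k$ of these then the total is at most $M-1+\sum M_k^2\le M^2$.
\end{proof}

\begin{lemma}\label{lem:common}
Let $B_0,\dots,B_\ell$ be a path in the graph of bases.
There is a basis $L$ which, for every $t$, is an expansion of $B_t$ by trees of height at most $\ell$.
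\end{lemma}
\begin{proof}
For $\ell=0$ take $L=B_0$.
Suppose that $L'$ serves for $B_0,\dots,B_{\ell-1}$.
If $B_\ell$ is a contraction of $B_{\ell-1}$ then take $L=L'$.
Otherwise $B_\ell$ is obtained by expanding some $b\in B_{\ell-1}$ in colour $i$.
Let $L$ be the result of expanding every element of $L'$ once in colour $i$.
All leaves of the resulting tree on $b$ have positive $i$-degree, so by Lemma~\ref{lem:inter} its root may be given colour $i$.
Hence $L$ is an expansion of $B_\ell$.
Interchanges do not alter the height of a tree, so the bound on heights follows.
\end{proof}

\subsection{The groups}

Bijections of $X$ are written on the right.
For such a bijection $g$, and $b\colon Y\to X$, define $bg$ by $(bg)(y)=b(y)g$.
This action commutes with expansion and contraction, so if $g$ takes one basis to a basis then it permutes the set of all bases.

\begin{definition}
Let $G$ be the group of bijections of $X$ which permute the bases.
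In type (S), let $F\le T\le G$ be the subgroups preserving, respectively, the linear order and the cyclic order of $[0,r)$.
\end{definition}

Every bijection between two bases is induced by a unique element of $G$.
Applying Lemma~\ref{lem:common} to a path from $\cxx$ to $\cxx g$, we see that each $g\in G$ takes some expansion of $\cxx$ to another, which is the usual description of these groups.

\begin{example}
If $s=1$ then $G$ is the Higman-Thompson group $G_{n_1,r}$.
In type (B), if $r=1$ and every $n_i=2$, then $G=sV$.
In type (S), if $r=1$ and $(n_1,\dots,n_s)=(p,q)$, then $F$, $T$ and $G$ are Stein's groups $F_{p,q}$, $T_{p,q}$ and $V_{p,q}$.
\end{example}

We use two known facts.
First, all these groups are finitely presented: see \cite{B05,HM} for $sV$, \cite{MMN} for $G$ in general, and \cite{St} for type (S).
Secondly, $F$ consists of all the increasing piecewise linear bijections of $[0,r)$ which have finitely many breakpoints, all in $\ZZ[1/(n_1\cdots n_s)]$, and slopes in the multiplicative group generated by the $n_i$ \cite{St}.

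In type (S) we call a basis \emph{ordered} if it can be reached from $\cxx$ by expansions, and by contractions of consecutive elements taken from left to right.
The group $F$ permutes the ordered bases of any given size transitively.

\section{The lower bound}\label{sec:lower}

Let $H$ be a finitely presented group.
The \emph{area} of a word $w$ representing $1$ is the least $k$ such that $w$ is freely equal to a product of $k$ conjugates of relators and their inverses.
The \emph{Dehn function} $\delta_H(\ell)$ is the greatest area of such a word of length at most $\ell$.
Write $f\preceq f'$ if $f(\ell)\le Cf'(C\ell+C)+C\ell+C$ for some constant $C$, and $f\simeq f'$ if also $f'\preceq f$.
Up to $\simeq$, the Dehn function depends only on the quasi-isometry class of $H$, and all exponential functions are equivalent.

Throughout this section $s=2$, and $H$ is a finitely presented subgroup of $G$.
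Fix a finite presentation of $H$, whose relators have length at most $R$, and let $\Sigma$ consist of the generators and their inverses.
In the Cayley graph $g$ is joined to $g\sigma$, for $\sigma\in\Sigma$.

\subsection{Exponents and depths}

For $g\in G$, $z\in X$ and $i\in\{1,2\}$ we define an \emph{exponent} $h_i(g,z)$ and a \emph{depth} $a_i(g,z)$.

In type (B), on some neighbourhood of $z$ the map $g$ changes the $i$th coordinate by a rule $u\xi\mapsto u'\xi$, where $u$ and $u'$ are finite words.
There is exactly one such rule in which $u$ and $u'$ do not end in the same digit, and all others come from it by adding a common suffix.
For this rule put
\[h_i(g,z)=|u|-|u'|\quad\text{and}\quad a_i(g,z)=|u|.\]

In type (S), for non-zero $\omega\in\ZZ[1/(n_1n_2)]$ let $\nu_1(\omega)$ be the least integer $a$ such that $n_1^a\omega\in\ZZ[1/n_2]$, and put $\nu_1(0)=-\infty$.
The least such integer exists because $n_1$ and $n_2$ are coprime.
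Then
\[\nu_1(n_1^kn_2^l\omega)=\nu_1(\omega)-k\quad\text{and}\quad
\nu_1(\omega+\omega')\le\max\{\nu_1(\omega),\nu_1(\omega')\},\]
with equality in the second formula when $\nu_1(\omega)\neq\nu_1(\omega')$.
Define $\nu_2$ symmetrically.
On some interval $[z,z')$ the map $g$ has the form $y\mapsto n_1^{h_1}n_2^{h_2}(y+\omega)$, with $\omega\in\ZZ[1/(n_1n_2)]$.
Put
\[h_i(g,z)=h_i\quad\text{and}\quad a_i(g,z)=\max\{h_i,\nu_i(\omega)\}.\]

\begin{lemma}\label{lem:germ}
There is a constant $c$ such that the following hold, for all $g\in H$, $\sigma\in\Sigma$, $z\in X$ and $i\in\{1,2\}$.
\begin{enumerate}
\item For every $k$, the set of $z'\in X$ such that $h_1(g,z')\ge k$ and $h_2(g,z')\ge k$ has measure at most $(n_1n_2)^{-k}$.
\item $|h_i(g\sigma,z)-h_i(g,z)|\le c$.
\item If $a_i(g\sigma,z)\ne a_i(g,z)$ then $h_i(g,z)\ge a_i(g,z)-c$.
\end{enumerate}
\end{lemma}
\begin{proof}
At $z'$ the map $g$ multiplies measure by $n_1^{h_1(g,z')}n_2^{h_2(g,z')}$.
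As $g$ is injective and $\mu(X)=1$, the first statement follows.

Only finitely many local rules occur in the elements of $\Sigma$.
Choose $c\ge0$ to bound the lengths of the words in these rules, in type (B), and the numbers $|h_i|$ and $\nu_i(\omega)$, in type (S).
The second statement holds because $h_i(g\sigma,z)=h_i(g,z)+h_i(\sigma,zg)$.

For the third, we suppose that $a_i(g,z)>h_i(g,z)+c$ and show that the depth is unchanged.
In type (B), let $g$ have shortest rule $u\xi\mapsto u'\xi$ at $z$, and let $\sigma$ have shortest rule $v\xi\mapsto v'\xi$ at $zg$.
Then $|u'|>c\ge|v|$, so $u'=vu''$ with $u''$ non-empty.
Hence $g\sigma$ has rule $u\xi\mapsto v'u''\xi$.
As $u''$ ends in the same digit as $u'$, this rule is again shortest, and $a_i(g\sigma,z)=|u|=a_i(g,z)$.

In type (S), let the rules be $y\mapsto\lambda(y+\omega)$ for $g$ and $y\mapsto\lambda'(y+\omega')$ for $\sigma$.
Then $g\sigma$ has rule $y\mapsto\lambda\lambda'(y+\omega+\omega'/\lambda)$.
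We have $a_i(g,z)=\nu_i(\omega)>h_i(g,z)+c$, whereas both $\nu_i(\omega'/\lambda)$ and $h_i(g\sigma,z)$ are at most $h_i(g,z)+c$.
Therefore $a_i(g\sigma,z)=\nu_i(\omega)$.
\end{proof}

\begin{definition}
Given $z\in X$ and integers $m_1,m_2$, define $f_i\colon H\to\{0,1\}$ by setting $f_i(g)=1$ if and only if $a_i(g,z)\ge m_i$.
The \emph{winding number} of a closed path $g_0,\dots,g_\ell$ in the Cayley graph, with respect to $(z,m_1,m_2)$, is
\[\sum_{t=0}^{\ell-1}\frac{f_1(g_t)+f_1(g_{t+1})}{2}\,\bigl(f_2(g_{t+1})-f_2(g_t)\bigr).\]
The winding number of a word representing $1$ is that of the path through its prefixes.
\end{definition}

\begin{example}\label{ex:square}
Suppose that, ignoring repetitions, $(f_1,f_2)$ takes in turn the values
\[(0,0),\quad(1,0),\quad(1,1),\quad(0,1),\quad(0,0).\]
Only the edge from $(1,0)$ to $(1,1)$ contributes, so the sum is $1$.
\end{example}

\begin{lemma}\label{lem:criterion}
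Let $w$ be a word representing $1$ in $H$, let $E\subseteq X$ be measurable and let $m$ be an integer.
Suppose that for each $z\in E$ there are $m_1,m_2\ge m$ such that $w$ has non-zero winding number with respect to $(z,m_1,m_2)$.
Then
\[\Area(w)\ge\mu(E)\,(n_1n_2)^{m-c(R+1)}.\]
\end{lemma}
\begin{proof}
Write $w$, in the free group, as $\prod_{j=1}^k u_j\rho_j^{\pm1}u_j^{-1}$, where the $\rho_j$ are relators and $k=\Area(w)$.
Let $C_j$ be the closed path which starts at $u_j$ and is labelled $\rho_j^{\pm1}$.

Fix $z\in E$ and the corresponding $m_1,m_2$.
The contribution of an edge to the winding number changes sign when the edge is reversed.
Thus the winding number of $w$ is the sum of those of the $C_j$, and some $C_j$ has non-zero winding number.
The function $f_2$ is not constant on this $C_j$, for otherwise every term would vanish.
Nor is $f_1$, for otherwise the sum would telescope.

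For each $i$ there is therefore an edge of $C_j$ joining vertices $g$ and $g\sigma$ with $a_i(g,z)\ge m_i>a_i(g\sigma,z)$.
By the third part of Lemma~\ref{lem:germ} we have $h_i(g,z)\ge m-c$, and by the second part $h_i(u_j,z)\ge m-c(R+1)$.
This shows that $E$ is covered by the $k$ sets
\[\{z\in X\mid h_1(u_j,z)\ge m-c(R+1)\text{ and }h_2(u_j,z)\ge m-c(R+1)\}.\]
By the first part of Lemma~\ref{lem:germ}, each has measure at most $(n_1n_2)^{c(R+1)-m}$.
\end{proof}

\subsection{Brin's groups}

Suppose that $G$ has type (B), and put $M=1+(n_1-1)(n_2-1)$.
Let $u_1,\dots,u_M$ be the addresses of the leaves of an $n_1$-ary tree with $n_2-1$ internal vertices.
Let $v_1,\dots,v_M$ be those of an $n_2$-ary tree with $n_1-1$ internal vertices.
Define $\beta\in G$, on each copy of $Y$, by
\[(u_kx,\,y)\beta=(x,\,v_ky),\qquad k=1,\dots,M.\]
Let $\varphi_i\in G$ add $1$, modulo $n_i$, to the first digit of the $i$th coordinate.
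In $2V$ we have $M=2$, and $\beta$ is the baker's map.

\begin{proposition}\label{prop:brin}
If $H$ is a finitely presented subgroup of $G$ containing $\beta$, $\varphi_1$ and $\varphi_2$, then $\delta_H(\ell)\succeq2^\ell$.
\end{proposition}
\begin{proof}
We may include these three elements among the generators. For $m\ge1$ let
\[P=\beta^m\varphi_1\beta^{-m},\qquad Q=\beta^{-m}\varphi_2\beta^m,\qquad w=PQP^{-1}Q^{-1}.\]
The word $w$ has length $8m+4$.
Each point $z$ of a copy of $Y$ can be written uniquely as
\[z=(u_{k_1}\cdots u_{k_m}x,\ v_{l_1}\cdots v_{l_m}y).\]
Put $m_1=|u_{k_1}\cdots u_{k_m}|+1$ and $m_2=|v_{l_1}\cdots v_{l_m}|+1$, so that $m_1,m_2>m$.
Let $x^+$ and $y^+$ be the results of adding $1$ to the first digits of $x$ and $y$.

Consider a prefix $g$ of $w$ in which $\beta$ has exponent sum $j$, so $-m\le j\le m$.
Put $x^*=x^+$ if $g$ includes the letter $\varphi_1$ but not the letter $\varphi_1^{-1}$, and $x^*=x$ otherwise.
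Define $y^*$ in the same way, using $\varphi_2$.
The letters $\varphi_1^{\pm1}$ occur when $j=m$, and the letters $\varphi_2^{\pm1}$ when $j=-m$.
By induction on the length of $g$, it follows that
\[
zg=\begin{cases}
(u_{k_{j+1}}\cdots u_{k_m}x^*,\ \ v_{k_j}\cdots v_{k_1}v_{l_1}\cdots v_{l_m}y^*)&\text{if }j\ge0,\\[2pt]
(u_{l_{|j|}}\cdots u_{l_1}u_{k_1}\cdots u_{k_m}x^*,\ \ v_{l_{|j|+1}}\cdots v_{l_m}y^*)&\text{if }j\le0,
\end{cases}
\]
for all $x$ and $y$. In particular $w$ represents $1$.

The formula shows that $a_1(g,z)<m_1$ if $x^*=x$, and that $a_1(g,z)=m_1$ if $x^*=x^+$.
The same holds for $a_2$, $m_2$ and $y^*$.
Hence $(f_1,f_2)$ takes the values listed in Example~\ref{ex:square}, and $w$ has winding number $1$ with respect to $(z,m_1,m_2)$.
Lemma~\ref{lem:criterion}, with $E=X$, gives
\[\Area(w)\ge(n_1n_2)^{m-c(R+1)}.\qedhere\]
\end{proof}

\subsection{Stein's groups}

In type (S) we imitate the words above by translations on a small interval.
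Their commutator need not be trivial outside this interval, so a second commutator is taken to obtain a relation.

\begin{proposition}\label{prop:stein}
If $G$ has type (S), and $H$ is a finitely presented group with $F\le H\le G$, then $\delta_H(\ell)\succeq2^\ell$.
\end{proposition}
\begin{proof}
Put $n=n_1n_2\ge6$, $\rho=n^{-2}$, $\eta=n^{-4}$ and $I=[\eta,2\eta]$.
Let $\theta=n^{-k}$ and $\e=(n_1-1)\theta$, where $k$ is fixed so large that
\[n_1\theta\le\eta/n,\qquad 2n\e\le\eta,\qquad e_i:=\nu_i(\e)\ge1\quad(i=1,2).\]
We add the following elements of $F$ to the generators. Each is the identity outside the intervals mentioned.
\begin{itemize}
\item For $i=1,2$, let $\psi_i$ have slope $n_i$ on $[0,\rho]$ and slope $1/n_i$ on $[\rho,(n_i+1)\rho]$.
\item Let $\tau$ have slopes $n_1$, $1$ and $1/n_1$ on $[0,\theta]$, $[\theta,\rho]$ and $[\rho,\rho+n_1\theta]$ respectively.
\item Let $d$ have slope $n_1$ on $[\eta,\eta+\eta/n^2]$, and slope $1/n_1$ on the adjacent interval of length $n_1\eta/n^2$. Let $E$ be the interior of the latter interval.
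\end{itemize}
On the interval $J=[\eta/n,3n\eta]\subseteq[n_1\theta,\rho]$, the map $\psi_i^{\pm1}$ is multiplication by $n_i^{\pm1}$ and the map $\tau^{\pm1}$ is addition of $\pm\e$.
The element $d$ is supported in $I$.

Given $m$, build a word $W$ one letter at a time.
Append $\psi_1$ if the product of the multipliers of the letters so far is at most $1$, and append $\psi_2^{-1}$ otherwise.
Stop as soon as both letters have been used at least $m$ times.
All the partial products lie in $[1/n,n]$.
The final product is $\lambda=n_1^{k_1}n_2^{-k_2}$, where $\min\{k_1,k_2\}=m$, and so $W$ has length $O(m)$.
Let $\overline W$ be obtained from $W$ by inverting each letter, keeping the order, and put
\[P=W\tau W^{-1},\qquad Q=\overline W\tau\overline W^{-1},\qquad C=PQP^{-1}Q^{-1}.\]

We claim that each prefix of $C$ acts on $I$ by a rule
\begin{equation}\label{eq:rule}
y\mapsto\lambda'(y+\omega),
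\end{equation}
where $\lambda'$ is a partial product of $W$ or of $\overline W$.
The number $\omega$ changes only at the four letters $\tau^{\pm1}$, and takes in turn the values
\[0,\qquad\e/\lambda,\qquad\e/\lambda+\e\lambda,\qquad\e\lambda,\qquad0.\]
Indeed these values lie between $0$ and $2n\e\le\eta$, so every rule of this form takes $I$ into $J$.
The claim follows by induction on the length of the prefix.
In particular $C$ fixes $I$ pointwise, and so commutes with $d$.
Thus $w=CdC^{-1}d^{-1}$ is a word of length $O(m)$ representing $1$.

Let $z\in E$ and put $m_i=k_i+e_i$.
The exponents of the rules \eqref{eq:rule} satisfy $h_i\le k_i<m_i$, and
\[\nu_1(\e/\lambda)=m_1>\nu_1(\e\lambda),\qquad\nu_2(\e\lambda)=m_2>\nu_2(\e/\lambda).\]
So along $C$ the pair $(f_1,f_2)$ takes the values listed in Example~\ref{ex:square}, and this part of $w$ contributes $1$ to the winding number.

It remains to see that the rest of $w$ contributes nothing.
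On $E$ the map $d$ has a rule $y\mapsto n_1^{-1}(y+\omega_0)$, where $\omega_0$ is independent of $m$, and $zd$ lies in the interior of $I$.
As $C$ fixes $I$ pointwise, each prefix of $C^{-1}$ agrees on $I$ with a prefix of $C$.
Therefore, if $g$ is $Cd$ followed by a prefix of $C^{-1}$, the rule for $g$ at $z$ is
\[y\mapsto\lambda'n_1^{-1}(y+\omega_0+n_1\omega),\]
with $\lambda'$ and $\omega$ as in \eqref{eq:rule}.
Here $h_1<m_1$ and $\nu_1(n_1\omega)\le m_1-1$.
Provided that $m>\nu_1(\omega_0)$, we obtain $f_1(g)=0$.
Hence $f_1$ vanishes on the whole of the path after $C$, and $w$ has winding number $1$.

For all large $m$, Lemma~\ref{lem:criterion} now gives $\Area(w)\ge\mu(E)\,n^{m-c(R+1)}$.
As $E$ does not depend on $m$, the result follows.
\end{proof}

\section{The upper bound}\label{sec:upper}

In this section $s$ is arbitrary.
A closed path of bases will be replaced by a closed path of formal forests, from which letters can be deleted one at a time.

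\subsection{Forests}

Let $L$ be a finite set of \emph{letters}.
A \emph{term} is a letter, or an expression $(S,S')_i$, where $i$ is a colour and $S,S'$ are terms with no letter in common.
A \emph{forest} on $L$ is a set of terms, called its \emph{roots}, in which every letter occurs exactly once.
Its \emph{width} is the number of roots.
The \emph{level} of a subterm is the number of subterms properly containing it, and the \emph{height} of a forest is the greatest level of a letter.

A \emph{merge} replaces two roots $S,S'$ by $(S,S')_i$, and a \emph{split} is the reverse move.
A \emph{path} $\gamma$ is a sequence of such moves, and $|\gamma|$ is their number.
The width and height of a path are the maxima over its forests.
A path \emph{preserves} a term $x$ if $x$ is a subterm of all its forests.

Two moves which involve disjoint sets of letters can be made in either order, and so form a \emph{square}.
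Two paths are \emph{homotopic in width $K$, using $k$ squares}, if one can be changed into the other by pushing across $k$ squares and by inserting and deleting backtracks, with all forests of width at most $K$.
The number of squares needed to contract a closed path is unchanged by conjugation.

We use three constructions.

\medskip\noindent\textbf{Adjoining a root.}
If $Z$ is a term on new letters then $\gamma+Z$ is obtained by adding $Z$ as a root to every forest of $\gamma$.
We allow $Z$ to be absent.
Moving a merge along $\gamma$, one step at a time, shows the following.
\begin{quote}
$(*)$\quad The path $\gamma+Z+Z'$ is homotopic, using $|\gamma|$ squares, to the path which merges $Z$ and $Z'$ to form $(Z,Z')_i$, follows $\gamma+(Z,Z')_i$, and then splits $(Z,Z')_i$.
\end{quote}

\noindent\textbf{Deletion.}
If $\gamma$ preserves $x$ then $\gamma\setminus x$ is obtained as follows.
In each forest, remove $x$ if it is a root, and otherwise replace the subterm $(x,a)_i$ or $(a,x)_i$ by $a$.
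Each move becomes a move or disappears.
Deletion does not increase length, width or height, and commutes with concatenation and reversal of paths.

\medskip\noindent\textbf{Exposure.}
Let $S$ be a subterm of level $h$ in a forest.
Split the root containing $S$, and repeat until $S$ is a root.
Each piece split off to the left of $S$ is at once merged onto the right of a term collecting such pieces.
Each piece split off to the right is merged onto the left of a second collecting term.
All these merges have colour $1$.
We call this path the \emph{exposure} of $S$.
It has length at most $2h$, increases the width by at most $3$ and the height by at most $h$, and never increases the level of $S$.

\medskip
The proof of the next lemma is a recursion of the same kind as that for the Tower of Hanoi.

\begin{lemma}\label{lem:park}
Let $\gamma$ be a path of width at most $K$ which preserves a term $x$.
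Suppose that $x$ is a root at both ends of $\gamma$ and has level at most $D$ throughout.
Then, for any $Z$, the paths $\gamma+Z$ and $(\gamma\setminus x)+x+Z$ are homotopic in width $K+3$, using at most $3(2^D-1)|\gamma|$ squares.
\end{lemma}
\begin{proof}
We use induction on $D$.
The two paths agree at every move before and after which $x$ is a root, and this settles the case $D=0$.
The remaining moves of $\gamma$ fall into disjoint subpaths of the following form: $x$ is merged with a root $a$ to form a term $y$; then comes a path $\zeta$ preserving $y$; and then $y$ is split.
The term $y$ is a root at both ends of $\zeta$, and has level at most $D-1$ throughout.
The corresponding part of the second path is $(\zeta\setminus x)+x+Z$.
We show that both parts are homotopic to
\begin{equation}\label{eq:target}
(\zeta\setminus y)+a+x+Z.
\end{equation}

For the first, the inductive hypothesis replaces $\zeta+Z$ by $(\zeta\setminus y)+y+Z$.
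Then $(*)$ cancels the merge and split of $y$, giving \eqref{eq:target}.

For the second, use $(*)$ to replace the roots $Z$ and $x$ by the single root $Z'=(Z,x)_1$.
(If $Z$ is absent, put $Z'=x$.)
The path $\zeta\setminus x$ has width at most $K$ and preserves $a$, which is a root at both ends and has level at most $D-1$.
By induction we may replace $(\zeta\setminus x)+Z'$ by $(\zeta\setminus y)+a+Z'$.
Another application of $(*)$ gives \eqref{eq:target}.

All forests used have width at most $K+3$, and the number of squares is at most
\[2\cdot3(2^{D-1}-1)|\zeta|+3|\zeta|=3(2^D-1)|\zeta|.\]
Summing over the subpaths completes the proof.
\end{proof}

\begin{corollary}\label{cor:contract}
A closed path $\gamma$ of forests on $L$, of width at most $K$ and height at most $D$, can be contracted in width $K+6$ using at most $2^{D+2}\,|L|\,(|\gamma|+4D)$ squares.
\end{corollary}
\begin{proof}
We prove this for $\gamma+Z$, with $Z$ arbitrary, by induction on $|L|$.
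If $L$ is empty there is nothing to prove.
Otherwise choose a letter $x$, and let $\pi$ be its exposure in the initial forest of $\gamma$.
The path $\pi^{-1}\gamma\pi$ has width at most $K+3$ and length at most $|\gamma|+4D$.
Along it $x$ has level at most $D$, and $x$ is a root at both ends.
By Lemma~\ref{lem:park}, at most $3\cdot2^D(|\gamma|+4D)$ squares change $(\pi^{-1}\gamma\pi)+Z$ into a conjugate of $(\gamma\setminus x)+x+Z$.
By $(*)$, at most $|\gamma|$ more change this into a conjugate of $(\gamma\setminus x)+Z'$, with $Z'$ as in the proof of that lemma.
The inductive hypothesis now applies to $\gamma\setminus x$.
\end{proof}

\subsection{The filling algorithm}

Now let $L$ be a basis, and regard its elements as letters.
To each term $S$ we assign a sequence $\ev(S)$ of injections $Y\to X$.
For a letter this is the letter itself.
To obtain $\ev((S,S')_i)$, concatenate $\ev(S)$ and $\ev(S')$ and then, for as long as there are at least $n_i$ entries, replace the first $n_i$ entries by their contraction of colour $i$.
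Thus $\ev(S)$ always has fewer than $N$ entries.

The \emph{value} of a forest is the set of all entries of the sequences $\ev(S)$, as $S$ runs over its roots.
It is obtained from $L$ by contractions, so it is a basis, and its size is at most $N$ times the width.
A merge determines a path of at most $2N$ simple contractions, and the corresponding split determines the reverse path.
So every path of forests has a value, which is a path of bases, and the value of a square is a closed path of length at most $8N$.

A tree $\mathcal T$ on $b$, with leaves in $L$, determines a term $[\mathcal T]$.
A single leaf gives a letter.
If the root has colour $i$ and subtrees $\mathcal T_0,\dots,\mathcal T_{n_i-1}$ then
\[[\mathcal T]=\bigl(\cdots(([\mathcal T_0],[\mathcal T_1])_i,[\mathcal T_2])_i\cdots,[\mathcal T_{n_i-1}]\bigr)_i.\]
By induction $\ev([\mathcal T])=(b)$.
The value of the $n_i-1$ merges just displayed is the simple contraction which forms $b$.
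The height of $[\mathcal T]$ is at most $N$ times that of $\mathcal T$.

\begin{algorithm}\label{alg:fill}
Let $B_0,\dots,B_\ell=B_0$ be a closed path of bases, each of size at most $K$. Indices are read modulo $\ell$.
\begin{enumerate}[\bfseries Step 1:]
\item Construct the common expansion $L$ of Lemma~\ref{lem:common}.
\item For each $t$, choose trees with leaves $L$ on the elements of the larger of $B_t$ and $B_{t+1}$.
Joining $n_i$ of these at a new root, of the appropriate colour $i$, gives trees on the elements of the smaller basis.
The associated forests are joined by a path $\gamma_t$, of length less than $N$, whose value is the edge from $B_t$ to $B_{t+1}$.
\item The end of $\gamma_{t-1}$ and the start of $\gamma_t$ come from two families of trees on $B_t$ with leaves $L$.
Connect these families by interchanges, using Lemma~\ref{lem:inter}.
\item Each interchange replaces a subterm $S$ of a forest by a subterm $S'$.
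Realise it by a path $\pi\kappa(\pi')^{-1}$, where $\pi$ and $\pi'$ are the exposures of $S$ and $S'$.
The path $\kappa$ splits $S$ into the terms belonging to the grandchildren of the interchange, and merges these to form $S'$.
\item Concatenate the paths of Steps 2 and 4 to form a closed path $\gamma$.
Contract $\gamma$ by Corollary~\ref{cor:contract}, and take values.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{prop:fill}
For every $K$ there is a constant $C$ with the following property.
Every closed path of length $\ell\ge1$, through bases of size at most $K$, is freely equal to a product of at most $C^\ell$ conjugates of closed paths of length at most $C$.
All the bases involved have size at most $C$.
In type (S) the same holds with ordered bases throughout.
\end{proposition}
\begin{proof}
Apply Algorithm~\ref{alg:fill}.
The height of a tree is determined by its root and its leaves, so every tree which occurs has height at most $\ell$, and $|L|\le KN^\ell$.
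In Step 3 the two trees on an element $b\in B_t$ have the same leaves, namely the elements of $L$ whose images lie in that of $b$.
So Lemma~\ref{lem:inter} applies, and at most $\ell|L|^2$ interchanges are used in all.

In Step 4 we have $\ev(S)=\ev(S')$.
The path $\pi'$ is obtained from $\pi$ by substituting $S'$ for $S$, so $\pi$ and $\pi'$ have the same value.
The path $\kappa$ has length at most $2N^2$, and its value is closed.
Hence the value of $\pi\kappa(\pi')^{-1}$ is a conjugate of a closed path of length at most $4N^3$.
It follows that the value of $\gamma$ differs from the given path by at most $\ell|L|^2$ such conjugates.

The path $\gamma$ has width at most $K+N^2+3$, height at most $2N\ell$, and length at most
\[\ell\bigl(N+|L|^2(4N\ell+2N^2)\bigr).\]
By Corollary~\ref{cor:contract} it can be contracted in width $K+N^2+9$, using a number of squares which is bounded exponentially in $\ell$.
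The value of each square is a closed path of length at most $8N$, through bases of bounded size.
This proves the first assertion.

Suppose now that the $B_t$ are ordered.
Then $L$ is ordered, and we admit only forests in which the letters of each root are consecutive and occur in their given order.
The values of these forests, and of moves between them, involve only ordered bases.
In type (S) an interchange keeps the grandchildren in the same order, and exposure preserves the order of letters, so $\gamma$ is admissible.
In Corollary~\ref{cor:contract} take $x$ to be the leftmost letter of $\gamma$, and keep $Z$ to its left.
In every application of Lemma~\ref{lem:park} the term $x$ then begins with the leftmost letter outside $Z$.
Consequently $y$ has the form $(x,a)_i$, the terms $y$ and $a$ have the same property in $\zeta$ and $\zeta\setminus x$ respectively, and $(Z,x)_1$ is a merge of adjacent roots.
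So all forests used are admissible.
\end{proof}

\section{The Dehn function}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $G$ be a group of type (B) or (S), with any parameters $r$ and $n_1,\dots,n_s$.
\begin{enumerate}
\item In every dimension $\delta_G(\ell)\preceq2^\ell$. In type (S), also $\delta_F(\ell)\preceq2^\ell$.
\item If $s=2$ then $\delta_G(\ell)\simeq2^\ell$. In type (S), also $\delta_F(\ell)\simeq2^\ell$ and $\delta_T(\ell)\succeq2^\ell$.
\end{enumerate}
\end{theorem}
\begin{proof}
The lower bounds are given by Propositions~\ref{prop:brin} and~\ref{prop:stein}, so it remains to prove the first statement.
We do so for $G$. The proof for $F$ is the same, using ordered bases.

Fix a finite presentation of $G$, and for each generator or inverse generator $\sigma$ fix a path of bases from $\cxx$ to $\cxx\sigma^{-1}$.
Let $w$ be a word of length $\ell$ representing $1$, with prefixes $g_0,\dots,g_\ell$.
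Translating the chosen paths by the elements $g_t^{-1}$ gives a closed path $\Pi$ through the bases $\cxx g_t^{-1}$.
It has length $O(\ell)$, and the sizes of its bases are bounded by a constant $K$ independent of $w$.
Let $C\ge K$ be given by Proposition~\ref{prop:fill}.

For each size $k$ which occurs choose a basis $X_k$ of that size, with $X_r=\cxx$.
For each basis $B$ choose $g_B\in G$ such that $Bg_B=X_{|B|}$.
If $B$ and $B'$ are adjacent, and of size at most $C$, then $g_B^{-1}g_{B'}$ takes a neighbour of $X_{|B|}$ to $X_{|B'|}$.
A basis has finitely many neighbours and a finite stabiliser, so there are only finitely many such elements.
The map $B\mapsto g_B$ therefore extends to a map from the graph of bases of size at most $C$ to the Cayley graph, which takes edges to paths of bounded length.

Closed paths of length at most $C$ go to closed paths of bounded length, and so of bounded area.
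By Proposition~\ref{prop:fill}, the image of $\Pi$ has area at most $2^{O(\ell)}$.
Finally, if $B=\cxx g_t^{-1}$ then $g_t^{-1}g_B$ lies in the finite stabiliser of $\cxx$.
So the image of $\Pi$ and the path labelled $w$ differ by $\ell$ closed paths of bounded length.
Hence $\Area(w)\le2^{O(\ell)}$.
\end{proof}

\begin{corollary}
The finitely presented simple group $2V$ has exponential Dehn function.
So do $F_{p,q}$ and $V_{p,q}$, for all coprime $p,q\ge2$.
None of these groups, and none of the groups $T_{p,q}$, is automatic or quasi-isometric to one of Thompson's original three groups.
\end{corollary}
\begin{proof}
The first two statements are cases of Theorem~\ref{thm:main}.
Automatic groups have at most quadratic Dehn function \cite{Ep}, and Thompson's three groups have polynomially bounded Dehn functions \cite{Gu00}.
\end{proof}

\begin{remark}
The hypothesis $s=2$ is needed for the first part of Lemma~\ref{lem:germ}.
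With a third colour, two large exponents can be offset by a negative third exponent, and no large magnification need occur.
Thus for $sV$ with $s\ge3$ the gap between the upper bound of Theorem~\ref{thm:main} and the conditional lower bound of \cite{Bir} remains.
\end{remark}

\end{document}
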